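\documentclass[oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{question}[equation]{Question}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{assumption}[equation]{Assumption}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\scl}{\operatorname{scl}}
\newcommand{\sur}{\operatorname{sur}}

\title[Irrational stable commutator length]{Irrational stable commutator length in hyperbolic 3-manifold groups}
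\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Stable commutator length is rational in free groups, by a theorem of Calegari, and can be irrational in finitely presented groups, by examples of Zhuang. Here we show that it can be irrational in word hyperbolic groups, and in the fundamental groups of closed and cusped hyperbolic 3-manifolds. The values are explicit. For instance, for every large integer $N$ the figure-eight knot group has an element of stable commutator length $2N+\sqrt5/10$. Our closed examples are surface bundles of any fiber genus at least two, and every real quadratic field occurs. The proof uses Euler characteristic to bound the number of curved pieces of a surface, and then determines what the flat pieces can achieve.
\end{abstract}

\maketitle

\section{Introduction}\label{Sec:Intro}

The stable commutator length $\scl(g)$ of a group element measures how efficiently surfaces can bound powers of $g$. It is a relative of the Thurston norm, but it is defined by an infimum that need not be attained, and so it need not be rational. Gromov asked whether it is rational, or at least algebraic, in finitely presented groups~\cite[6.C]{Gromov}. Calegari proved that it is rational in free groups, where the infimum is always attained~\cite{Calegari:Free}. Rationality was extended to free products of free abelian groups by Calegari~\cite{Calegari:Sails}, and to many graphs of groups by Chen~\cite{Chen}. In the other direction, Zhuang found finitely presented groups with transcendental values~\cite{Zhuang}, and Fournier-Facio and Lodha found algebraic irrational values~\cite{FournierFacioLodha}.

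Those irrational examples come from relatives of Thompson's groups, which are far from hyperbolic. To our knowledge, the rationality question has remained open for word hyperbolic groups, and for fundamental groups of hyperbolic 3-manifolds. These cases have a particular interest. A surface attaining the infimum is $\pi_1$-injective, and such surfaces have been used to build surface subgroups of hyperbolic groups~\cite{Calegari:Homology}.

In this paper, we answer the question negatively in both cases. The method comes from a different problem. To count essential surfaces in link complements, Purcell and Tsvietkova~\cite{PurcellTsvietkova} cut a surface into pieces of two kinds. The pieces of positive area are bounded in number by a multiple of the Euler characteristic, with a constant independent of the link. The pieces of zero area admit no such bound, but they fit together rigidly. We make the same division for surfaces bounding a word. Because the constants do not depend on the word, we can choose a word for which curved pieces never pay for themselves. What remains is an optimization over flat pieces, and its solution is a quadratic irrational.

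\subsection{Main results}

Our first theorem concerns closed manifolds, whose fundamental groups are torsion free and word hyperbolic.

\begin{named}{Theorem~\ref{Thm:Closed}}
Let $\tau\geq3$ be an integer, and let $d\geq 3$ be odd. There is a closed orientable hyperbolic 3-manifold $M$, fibering over the circle with fiber of genus $(d+1)/2$, such that for every sufficiently large integer $N$, some $g\in\pi_1(M)$ has
\[ \scl(g)=2dN-\frac{d-1}{2}+\frac d2\sqrt{\frac{\tau-2}{\tau+2}}. \]
\end{named}

The same proof applies to a family of punctured torus bundles.

\begin{named}{Theorem~\ref{Thm:Cusped}}
Let $\tau\geq 3$ be an integer, and let $M$ be the once-punctured torus bundle with monodromy $\left(\begin{smallmatrix}\tau&-1\\1&0\end{smallmatrix}\right)$. For every sufficiently large integer $N$, some $g\in\pi_1(M)$ has
\[ \scl(g)=2N+\frac12\sqrt{\frac{\tau-2}{\tau+2}}. \]
In particular, the value $2N+\sqrt5/10$ occurs in the figure-eight knot group.
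\end{named}

\begin{named}{Corollary~\ref{Cor:Fields}}
Every real quadratic field is generated by the stable commutator length of an element in the fundamental group of a closed hyperbolic 3-manifold. Such an element has no extremal surface.
\end{named}

The source of the irrationality is easy to describe. Iterating the monodromy on a fixed curve in the fiber gives long curves whose slopes approach an invariant direction. In the 3-manifold they are all homotopic to the original curve, so they can be filled at bounded cost. We design $g$ so that a surface gains slightly from pushing the slopes of certain curves as far as it can. Pushing them past the invariant direction costs more than it gains. The best slope is therefore the invariant one, which no closed curve has.

\subsection{Comparison to other results}

The piece count in~\cite{PurcellTsvietkova} is for embedded surfaces, as is its counterpart for hyperbolic 3-manifolds due to Lackenby and Tsvietkova~\cite{LackenbyTsvietkova}. Our surfaces are singular, so we use the strategy of those papers and not their theorems.

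Several other ingredients are borrowed. Describing a surface by bands that pair inverse letters goes back at least to Culler~\cite{Culler}, and optimizing the number of complementary disks is the basis of~\cite{Calegari:Free, Calegari:Sails, Chen}. Calegari and Walker used long words with small overlaps to force such a pairing in free groups~\cite{CalegariWalker}. Our markers play that role, and we follow them through a surface along tracks in the sense of Dunwoody~\cite{Dunwoody}. Our quasimorphism counts disjoint copies of a pattern, in the manner of Brooks~\cite{Brooks} and Epstein and Fujiwara~\cite{EpsteinFujiwara}. Calegari and Fujiwara used quasimorphisms of this kind to bound stable commutator length from below in hyperbolic groups~\cite{CalegariFujiwara}. Here the quasimorphism need not be sharp, since it only controls an error term.

\subsection{How far does the method go?}

The elements $g$ are long, and we do not try to find the least value of $N$. We use the fact that the stretch factor of the monodromy is quadratic, so we do not treat all hyperbolic 3-manifolds. Nor do we decide rationality in closed surface groups. See Question~\ref{Qn:Further}.

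\subsection{Organisation}

Section~\ref{Sec:Prelim} recalls stable commutator length and introduces a singular flat plane on which all our groups act. Section~\ref{Sec:Bends} constructs the quasimorphism, and Section~\ref{Sec:Markers} the markers. We define $g$ in Section~\ref{Sec:Word} and bound $\scl(g)$ from below in Section~\ref{Sec:Counting}. Section~\ref{Sec:Bundles} gives the matching upper bound and proves the main results.

\section{Preliminaries}\label{Sec:Prelim}

\subsection{Stable commutator length}

Our reference for this subsection is~\cite[Chapter~2]{Calegari:Book}. Let $H$ be a group, $X$ a $K(H,1)$, and $g\in H$. An \emph{admissible surface of degree $n\geq1$} is a compact oriented surface $S$ without closed components, mapped to $X$ so that its boundary components represent positive powers of $g$ with exponents summing to $n$. Let $\chi^-(S)$ be the sum of $\max\{0,-\chi\}$ over the components of $S$. Then
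\begin{equation}\label{Eqn:Scl}
\scl(g)=\inf_S \frac{\chi^-(S)}{2n}.
\end{equation}
This is finite exactly when a positive power of $g$ lies in $[H,H]$. It does not increase under homomorphisms. A surface attaining the infimum is \emph{extremal}.

A \emph{quasimorphism} is a function $\psi\colon H\to\RR$ whose \emph{defect} $D(\psi)=\sup|\psi(hh')-\psi(h)-\psi(h')|$ is finite. Its \emph{homogenization} $\phi(h)=\lim\psi(h^n)/n$ satisfies $|\phi-\psi|\leq D(\psi)$, and hence $D(\phi)\leq4D(\psi)$. It is \emph{homogeneous}, meaning $\phi(h^n)=n\phi(h)$ for all $n\in\ZZ$. Homogeneous quasimorphisms are constant on conjugacy classes.

\begin{theorem}[Bavard~\cite{Bavard}]\label{Thm:Bavard}
If a positive power of $g$ lies in $[H,H]$, then $\scl(g)$ is the supremum of $|\phi(g)|/2D(\phi)$ over homogeneous quasimorphisms with $D(\phi)>0$. It is zero if there are none.
\end{theorem}

We also use the following standard inequality.

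\begin{lemma}\label{Lem:Boundary}
Let $S$ be a compact oriented surface mapped to $X$, with boundary components representing $g_1,\dots,g_b$. For every homogeneous quasimorphism $\phi$, we have $|\sum\phi(g_i)|\leq D(\phi)\chi^-(S)$.
\end{lemma}

\begin{proof}
We may assume $S$ is connected, with boundary, and not a disk. Let $\gamma$ be its genus. A commutator is a product of two elements with opposite values of $\phi$. So the surface relation gives $2\gamma+b$ elements with trivial product, whose values sum to $\sum\phi(g_i)$. The last is the inverse of the product of the others, so this sum has absolute value at most $(2\gamma+b-2)D(\phi)$.
\end{proof}

\subsection{A plane tiled by squares}

\begin{assumption}\label{Ass:Parameters}
Throughout, fix an integer $\tau\geq3$ and an odd integer $c\geq3$. Set
\[ A=\begin{pmatrix}\tau&-1\\1&0\end{pmatrix},\qquad \lambda=\frac{\tau+\sqrt{\tau^2-4}}{2}>2,\qquad \theta=\frac{\lambda-1}{\lambda+1}=\sqrt{\frac{\tau-2}{\tau+2}}. \]
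\end{assumption}

Regard the torus $T=\RR^2/\ZZ^2$ as an orbifold with a cone point of order $c$ at the origin. Its universal cover $P$ is a plane tiled by unit squares, with $4c$ squares at each vertex. The deck group
\[ \Gamma=\langle a,b\mid [a,b]^c\rangle \]
is a cocompact Fuchsian group, and is transitive on vertices. Fix a square with lower left corner $o$. We take $a$ and $b$ to carry this square to its right and upper neighbors. Let $G$ be the group of all lifts to $P$ of all powers of $A$.

There is a developing map $(u,v)\colon P\to\RR^2$ with $o\mapsto(0,0)$, and the vertices of $P$ are exactly the points over $\ZZ^2$. Define
\[ x=\lambda u-v,\qquad y=\lambda v-u. \]
These functions are $\tau$-Lipschitz, and $x+y=(\lambda-1)(u+v)$. A lift of $A^j$ multiplies differences of $x$ by $\lambda^j$ and differences of $y$ by $\lambda^{-j}$. In particular, $G$ preserves the signs of these differences, and $\Gamma$ preserves the differences themselves.

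\subsection{Geodesics}

We use standard facts about nonpositive curvature~\cite{BridsonHaefliger}. The plane $P$ is CAT(0), so points $p,q$ are joined by a unique geodesic $[p,q]$. It is also Gromov hyperbolic, since $\Gamma$ acts on it geometrically.

The directions at a vertex form a circle of length $2\pi c$. A path is geodesic exactly when it is straight away from the vertices, and its two directions at each interior vertex are at distance at least $\pi$ in this circle. Elements of $G$ induce homeomorphisms between these circles that commute with rotation by $\pi$. So they preserve the conditions of being at distance at least $\pi$, and at least $2\pi$. In particular, $G$ carries geodesics to geodesics.

By a \emph{line} we mean a bi-infinite straight line in $P$ that misses the vertices. A line is a geodesic and separates $P$ into two sides. A geodesic segment that crosses a line transversely meets it only once.

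\begin{definition}
An element $h\in\Gamma$ is an \emph{$a$-letter} if $ho$ is joined to $o$ by an edge and lies over $(1,0)$. It is a \emph{$b$-letter} if the same holds with $(0,1)$. A product of letters, possibly empty, is \emph{positive}.
\end{definition}

A product of letters $h=h_1\cdots h_r$ gives an edge path $o,\,h_1o,\,h_1h_2o,\,\dots,\,ho$, along which $u+v$ increases at unit speed. We call it a \emph{positive edge path}. Such paths are uniform quasigeodesics, and $h\neq1$ if $r\geq1$.

\begin{lemma}\label{Lem:Monotone}
If $h$ is positive, then $u+v$ is nondecreasing along $[o,ho]$.
\end{lemma}

\begin{proof}
Otherwise $[o,ho]$ crosses, in the decreasing direction, a line $L$ on which $u+v$ is a nonintegral constant. Call the side of $L$ on which $u+v$ is locally larger the upper side. Since the geodesic meets $L$ once, $o$ is on the upper side and $ho$ is on the lower side. But the positive edge path from $o$ to $ho$ can cross $L$ only from the lower side to the upper side.
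\end{proof}

\section{Counting bends}\label{Sec:Bends}

A geodesic that follows an invariant direction of $A$ keeps one of $x,y$ nearly constant. In this section, we build a quasimorphism on $G$ that counts places where a geodesic is forced to increase both. Call a line \emph{stable} if $x$ is constant on it. Distinct stable lines are disjoint.

\begin{definition}
An ordered pair $(L,L')$ of distinct stable lines is \emph{rising} if every geodesic from a point of $L$ to a point of $L'$ contains points $z,z'$, in this order, with $x(z)<x(z')$ and $y(z)<y(z')$.

For vertices $p,q$, order the stable lines that separate $p$ from $q$ by inclusion of the side containing $p$. Let $\rho(p,q)$ be the largest $k$ for which there are such lines $L_1<L_1'<\dots<L_k<L_k'$ with every $(L_i,L_i')$ rising.
\end{definition}

Rising pairs are carried to rising pairs by $G$, so $\rho$ is $G$-invariant.

\begin{lemma}\label{Lem:Quasimorphism}
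The number $\rho(p,q)$ is finite, and $\psi(h)=\rho(o,ho)-\rho(ho,o)$ is a quasimorphism on $G$ of defect at most $3$.
\end{lemma}

\begin{proof}
Join $p$ to $q$ by finitely many straight segments, each with $x$ or $y$ constant. Every stable line separating $p$ from $q$ meets one of the segments with $y$ constant. Suppose $L_i$ and $L_j$ meet the same one, with $i<j$. Then so does $L_i'$, which separates them. This is impossible, since $(L_i,L_i')$ is rising. So $\rho(p,q)$ is at most the number of segments.

Now take three vertices $p,q,r$. Consider the stable lines that separate $p$ from both $q$ and $r$. Let $\rho^+_p$ be the largest number of successive rising pairs among them when they are ordered away from $p$, and $\rho^-_p$ the same number when they are ordered toward $p$. Define $\rho^\pm_q$ and $\rho^\pm_r$ likewise.

The lines separating $p$ from $q$ are those that cut off $p$ from the other two points, followed by those that cut off $q$. In a sequence of successive pairs, at most one pair has a line of each kind. Hence
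\[ \rho(p,q)-\rho_p^+-\rho_q^-\in\{0,1\}, \]
and similarly for the other five ordered pairs of points. So both $\rho(p,q)+\rho(q,r)+\rho(r,p)$ and $\rho(q,p)+\rho(r,q)+\rho(p,r)$ exceed the sum of the six numbers $\rho_p^\pm,\rho_q^\pm,\rho_r^\pm$ by between $0$ and $3$. Taking $(p,q,r)=(o,ho,hh'o)$ bounds the defect.
\end{proof}

\begin{lemma}\label{Lem:Bends}
There is $R>0$, depending only on $\tau$ and $c$, with the following property. Suppose a positive edge path from $o$ to $ho$ contains vertices $w_0,\dots,w_r$, and that $x$ and $y$ both increase by at least $R$ from each $w_i$ to $w_{i+1}$. Then $\psi(h)\geq\lfloor r/3\rfloor$.
\end{lemma}

\begin{proof}
By Lemma~\ref{Lem:Monotone}, $x+y$ is nonincreasing along $[ho,o]$. So $\rho(ho,o)=0$, and we need only bound $\rho(o,ho)$.

By hyperbolicity, there is $\delta>0$ with two properties. Every positive edge path lies within $\delta$ of the geodesic joining its ends, and each side of a geodesic quadrilateral lies within $\delta$ of the union of the other three. Set $R=4\tau\delta+3$.

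Choose $z_i\in[o,ho]$ within $\delta$ of $w_i$. Both $x$ and $y$ increase by at least $2\tau\delta+3$ from $z_i$ to $z_{i+1}$. By Lemma~\ref{Lem:Monotone}, the $z_i$ occur in order along $[o,ho]$. Since $x$ takes only countably many values at vertices, for $0\leq i<r$ we can choose a stable line $L_i$ crossing $[z_i,z_{i+1}]$ transversely, with $x(L_i)$ within $1$ of the average of $x(z_i)$ and $x(z_{i+1})$. Then $|x(z_j)-x(L_i)|>\tau\delta$ for all $i,j$. So every $z_j$ is at distance more than $\delta$ from every $L_i$.

We claim $(L_{i-1},L_{i+1})$ is rising for $1\leq i\leq r-2$. Let $\sigma$ be a geodesic from $L_{i-1}$ to $L_{i+1}$. It forms a quadrilateral with segments of these two lines and the part of $[o,ho]$ between them. So there are $z,z'\in\sigma$ within $\delta$ of $z_i,z_{i+1}$ respectively. Both $x$ and $y$ increase by at least $3$ from $z$ to $z'$. The point $z$ is on the same side of $L_i$ as $z_i$ and $L_{i-1}$, while $z'$ is on the other side. Since $\sigma$ crosses $L_i$ once, $z$ precedes $z'$. This proves the claim.

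The pairs $(L_0,L_2),(L_3,L_5),\dots$ now give $\rho(o,ho)\geq\lfloor r/3\rfloor$.
\end{proof}

\section{Markers}\label{Sec:Markers}

We next find elements of $\Gamma$ that can be recognized from a very small part of their geodesics. They will take the place of free generators.

The \emph{turn} of $[p,q]$ at an interior vertex is the ordered pair of directions from that vertex to $p$ and to $q$. It is \emph{sharp} if these directions are at distance at least $2\pi$. The group $G$ preserves sharpness.

For vertices $p,q,r$, the intersection $[p,q]\cap[p,r]$ is an initial segment of both geodesics. We call it the \emph{leg} of the triangle at $p$. The legs at $p$ and $q$ have disjoint interiors, since at a common interior point the direction to $r$ would agree with both the direction to $q$ and the direction to $p$.

\begin{lemma}\label{Lem:Triangle}
All but at most two of the sharp turns of $[p,q]$ lie in the interior of the leg at $p$ or the leg at $q$.
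\end{lemma}

\begin{proof}
Suppose $[p,q]$ has a sharp turn at $w$. If $w\neq r$, then the direction from $w$ to $r$ is at distance at least $\pi$ from the direction to $p$ or from the direction to $q$. So $w$ lies on $[p,r]$ or on $[q,r]$, and this also holds if $w=r$. Thus $w$ lies in one of the two legs. It is interior to that leg unless it is the leg's far endpoint.
\end{proof}

Given elements $t_i\in\Gamma$, we call the $G$-translates of the turns of the geodesics $[o,t_io]$ and $[t_io,o]$ \emph{markers}.

\begin{lemma}\label{Lem:Markers}
Let $I$ be a finite set, and let $\Gamma'\leq\Gamma$ be transitive on the vertices of $P$. There are elements $t_i\in\Gamma'$, for $i\in I$, such that the following hold.
\begin{enumerate}
\item Each $[o,t_io]$ has exactly $36$ turns, all sharp.
\item If $h$ or $h^{-1}$ is positive, then no turn of $[o,ho]$ is a marker.
\item No element of $G$ carries a turn of $[o,t_io]$ to a turn of $[t_jo,o]$. If $h\in G$ carries a turn of $[o,t_io]$ to a turn of $[o,t_jo]$, then $i=j$ and $h=1$.
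\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{saddle connection} is a straight segment between vertices with no vertex in its interior. Its \emph{weight} is the product of the changes in $x$ and in $y$ along it. Weight is $G$-invariant.

For $\ell\geq1$, let $\xi_\ell=(\ell+1,\ell)$. This vector is primitive. Its $x$- and $y$-coordinates are $(\lambda-1)\ell+\lambda$ and $(\lambda-1)\ell-1$, which are positive and increasing in $\ell$. From any vertex there are $c$ saddle connections with displacement $\xi_\ell$, in directions spaced $2\pi$ apart. Since $c\geq3$, one of these directions is at distance at least $2\pi$ from any prescribed direction. The same holds for $-\xi_\ell$.

We may therefore build a geodesic from $o$, with all turns sharp, out of $37$ saddle connections with displacements
\[ \xi_\ell,\ -\xi_{\ell+1},\ \xi_{\ell+2},\ \dots,\ \xi_{\ell+36}. \]
Do this for each $i\in I$, using disjoint ranges of indices, and choose $t_i\in\Gamma'$ carrying $o$ to the endpoint. This gives~(1).

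On one side of a marker $x$ and $y$ both increase along the geodesic, and on the other side both decrease. So $u+v$ is not monotone there, and (2) follows from Lemma~\ref{Lem:Monotone}.

A marker determines the two saddle connections leaving its vertex in its two directions, and so has an ordered pair of weights. Weights strictly increase along each $[o,t_io]$, and no weight is used twice. So an element $h$ as in~(3) must carry a turn to itself. It then preserves a saddle connection and its displacement. Thus $h$ lies in $\Gamma$ and fixes that segment pointwise, so $h=1$.
\end{proof}

\section{The word}\label{Sec:Word}

Fix integers $d,N\geq1$, together with $a$-letters $a_1,\dots,a_d$ and $b$-letters $b_1,\dots,b_d$. Put
\[ E=4dN+1. \]
We define a directed graph $\calG$ with $E$ edges, each edge $e$ having a label $h_e\in\Gamma$.

The first component of $\calG$ is the \emph{ring}. Its vertex set is $\ZZ/2N$, and there are $2d$ edges from $i$ to $i+1$. Of these, $d$ are \emph{blank} and have label $1$. The other $d$ are \emph{lettered}, with labels $a_1,\dots,a_d$ if $i$ is even and $b_1,\dots,b_d$ if $i$ is odd. The second component of $\calG$ is one vertex with one loop, labeled $a_1^{-E}$. All paths in $\calG$ are directed, and the label of a path is the product of the labels of its edges.

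\begin{definition}\label{Def:Word}
Choose elements $t_i$ as in Lemma~\ref{Lem:Markers}, indexed by the vertices of $\calG$. Write $e^-$ and $e^+$ for the initial and terminal vertices of an edge $e$. Taking the edges of $\calG$ in any order, set
\begin{equation}\label{Eqn:Word}
g=\prod_e \bigl(t_{e^-}\,h_e\,t_{e^+}^{-1}\,a_1\bigr).
\end{equation}
We call the last factor $a_1$ in each bracket a \emph{spacer}.
\end{definition}

Pairing the symbols $t_i$ with the symbols $t_i^{-1}$ will arrange the edges into closed paths. A closed path of blank edges bounds a disk, so an efficient surface uses as few blank edges as possible in its other paths. The next lemma limits how few. Define the \emph{surplus} of a path $\omega$ in the ring to be
\[ \sur(\omega)=\theta\cdot\#\{\text{lettered edges of }\omega\}-\#\{\text{blank edges of }\omega\}, \]
counting with multiplicity. Let $\phi_0$ be the homogenization of $\psi$. By Lemma~\ref{Lem:Quasimorphism}, $|\phi_0-\psi|\leq3$ and $D(\phi_0)\leq12$.

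\begin{lemma}\label{Lem:Surplus}
Let $C=3(R+3)$, which depends only on $\tau$ and $c$. If $\omega$ is a path in the ring with label $h$, then $\sur(\omega)\leq C(\phi_0(h)+4)$. If $\omega$ is closed, then $\sur(\omega)\leq C\phi_0(h)$.
\end{lemma}

\begin{proof}
First consider any subpath, with $u$ edges labeled by $a$-letters and $v$ by $b$-letters. Along the corresponding edge path in $P$, the functions $x$ and $y$ change by $\Delta x=\lambda u-v$ and $\Delta y=\lambda v-u$. A direct calculation gives
\[ |u-v|=\theta(u+v)-\frac{2}{\lambda+1}\min\{\Delta x,\Delta y\}. \]
The subpath alternates between even and odd vertices, so it has at least $|u-v|-1$ blank edges. Its surplus is therefore at most
\begin{equation}\label{Eqn:Stretch}
1+\frac{2}{\lambda+1}\min\{\Delta x,\Delta y\}.
\end{equation}

Now repeatedly cut from $\omega$ the shortest initial subpath with $\min\{\Delta x,\Delta y\}\geq R$. Suppose this can be done exactly $r$ times, leaving a remainder that may be empty. One edge raises the minimum by at most $\lambda$. So by~\eqref{Eqn:Stretch}, each of the $r+1$ subpaths has surplus at most $R+3$. By Lemma~\ref{Lem:Bends}, $r+1\leq3(\psi(h)+1)$. Hence
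\[ \sur(\omega)\leq C(\psi(h)+1)\leq C(\phi_0(h)+4). \]
If $\omega$ is closed, apply this to $\omega^n$, divide by $n$, and let $n\to\infty$.
\end{proof}

\section{Counting the pieces of a surface}\label{Sec:Counting}

Let $X$ be a $K(G,1)$, and let $S$ be an admissible surface of degree $n$ for $g$. We first remove from $S$ the flat pieces that pair $t_i$ with $t_i^{-1}$. We then use Euler characteristic to control what is left.

\subsection{Strips}

Divide $\partial S$ into segments according to~\eqref{Eqn:Word}. There are \emph{$t$-segments}, labeled $t_i^{\pm1}$, segments corresponding to edges of $\calG$, and spacers. After a homotopy, each segment maps to a fixed based loop representing its label, and the loop for $t_i^{-1}$ is the reverse of the loop for $t_i$. The segments obey three rules.
\begin{enumerate}
\item A segment $t_i$ is preceded by a spacer and followed by an edge starting at $i$.
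\item A segment $t_i^{-1}$ is preceded by an edge ending at $i$ and followed by a spacer.
\item Any other two adjacent segments are either two spacers or consecutive edges of $\calG$.
\end{enumerate}
The third rule is vacuous at first.

Suppose a properly embedded arc joins the midpoints of segments labeled $t_i$ and $t_i^{-1}$, and maps to a null-homotopic loop in $X$. Thicken it to a rectangle having these segments as opposite sides. We call the rectangle a \emph{strip}. Its other two sides map to null-homotopic based loops, so we may delete the strip and shrink those sides to points. This raises $\chi$ by one and removes two $t$-segments. It joins a spacer to a spacer, and an edge ending at $i$ to an edge starting at $i$. So the rules are preserved.

Delete strips one at a time until there are none, and call the result $S'$. Let $U$ be the number of $t$-segments on $\partial S'$, and let $B$ be the number of disk components of $S'$. There were $2nE$ $t$-segments on $\partial S$, so
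\begin{equation}\label{Eqn:Euler}
-\chi(S)=nE-\frac U2+\chi^-(S')-B.
\end{equation}

Removing the $t$-segments from $\partial S'$ leaves arcs and circles, which we call \emph{runs}. By the rules, a run is a path in the ring, a path around the loop of $\calG$, or a sequence of spacers. In each case, its label or the inverse of its label is positive. Along a boundary component, the exponents of the $t$-segments alternate in sign. So at most $U/2$ of the runs in the ring are arcs.

\begin{lemma}\label{Lem:Unpaired}
No disk component of $S'$ has a $t$-segment, and $U\leq\chi^-(S')$.
\end{lemma}

\begin{proof}
Let $F$ be a component of $S'$ with $U_F>0$ $t$-segments, so $U_F\geq2$. Suppose $b_0$ of its boundary components have no $t$-segment. Since $F$ has at most $2-\chi(F)$ boundary components, $b_0\leq1-\chi(F)$.

Take as vertices the endpoints of the $t$-segments, and one endpoint of a segment on each of the other $b_0$ boundary components. Triangulate $F$ with just these vertices, allowing identifications among the sides of a triangle. The number of triangles is
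\begin{equation}\label{Eqn:Triangles}
2U_F+b_0-2\chi(F)\ \leq\ 2U_F+1-3\chi(F).
\end{equation}

Lift $F\to X$ to universal covers. Each lifted vertex maps to a lift of the basepoint, that is, to an element $h\in G$. Assign to it the point $ho\in P$, and assign to each lifted edge the geodesic between the points at its ends. On the edge, place one \emph{mark} for each turn of this geodesic that is a marker, in the same order.

In each lifted triangle, a marker interior to a leg gives marks on two sides. Join them by an arc cutting off the corresponding corner. The legs have disjoint interiors, so the arcs can be drawn disjointly. By Lemma~\ref{Lem:Triangle}, at most six marks on the sides of a triangle are not joined within that triangle. Call these \emph{loose ends}. The construction can be made equivariantly, so it descends to $F$. There the marks and arcs form finitely many embedded paths and circles, which we call \emph{tracks}. A path may be a single point.

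By Lemma~\ref{Lem:Markers}, there are $36$ marks on each $t$-segment and none on any run. We claim that no track joins two of these boundary marks. Suppose one does, and lift it. Orient all the edges it meets so that they cross it in the same direction. Two successive edges both point toward their common corner, or both point away from it. So the geodesics of all these oriented edges have a turn in common.

Reversing every orientation if necessary, the first edge runs from some $h$ to $ht_i$. By Lemma~\ref{Lem:Markers}(3), so does the last edge. Since $F$ is oriented, exactly one of these two edges has the boundary orientation. So their segments are labeled $t_i$ and $t_i^{-1}$, and they have the same image in the universal cover of $X$. Thus the track gives a strip. This contradicts the choice of $S'$ and proves the claim.

The $36U_F$ tracks that start on $\partial F$ therefore finish at distinct loose ends. By~\eqref{Eqn:Triangles},
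\[ 36U_F\leq6\bigl(2U_F+1-3\chi(F)\bigr),\qquad\text{that is,}\qquad 4U_F\leq1-3\chi(F). \]
Hence $\chi(F)\leq-1$ and $U_F\leq-\chi(F)$. Now sum over the components.
\end{proof}

\subsection{Disks}

It remains to bound the number $B$ in~\eqref{Eqn:Euler}. It is essential that the constant $C$ depends neither on $N$ nor on the elements $t_i$.

\begin{lemma}\label{Lem:Disks}
We have $B\leq dn(1-\theta)+\dfrac{19C}{N}\,\chi^-(S')$.
\end{lemma}

\begin{proof}
By Lemma~\ref{Lem:Unpaired}, each disk component of $S'$ is bounded by a single run, whose label must be trivial. A nonempty product of letters is nontrivial. So the run is a closed path of blank edges, and has length at least $2N$.

Let $\Omega$ be the collection of runs in the ring that do not bound disk components. Together they contain $2dNn$ lettered edges and at most $2dNn-2NB$ blank edges. Thus
\begin{equation}\label{Eqn:SurplusLower}
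\sum_{\omega\in\Omega}\sur(\omega)\geq2N\bigl(B-dn(1-\theta)\bigr).
\end{equation}

By Lemma~\ref{Lem:Boundary}, the values of $\phi_0$ on the components of $\partial S'$ sum to at most $12\chi^-(S')$. Split these components into $t$-segments and runs. There are $2U$ points of splitting, so the sum of the values changes by at most $24U$.

Each vertex of $\calG$ has as many incoming as outgoing edges. So $t_i$ and $t_i^{-1}$ appear equally often on $\partial S$, and hence on $\partial S'$. Their contributions cancel. The runs of spacers contribute $nE\phi_0(a_1)$, and the runs around the loop contribute $-nE\phi_0(a_1)$. The runs bounding disks contribute nothing. Writing $h_\omega$ for the label of $\omega$, we are left with
\[ \sum_{\omega\in\Omega}\phi_0(h_\omega)\leq12\chi^-(S')+24U. \]
At most $U/2$ members of $\Omega$ are arcs, and the rest are closed paths. By Lemmas~\ref{Lem:Surplus} and~\ref{Lem:Unpaired},
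\[ \sum_{\omega\in\Omega}\sur(\omega)\leq C\bigl(12\chi^-(S')+26U\bigr)\leq38C\chi^-(S'). \]
Combining this with~\eqref{Eqn:SurplusLower} gives the result.
\end{proof}

\begin{theorem}\label{Thm:Lower}
If $N\geq38C$, then the element $g$ of Definition~\ref{Def:Word} satisfies
\[ \scl(g)\geq\frac{E-d(1-\theta)}{2}\quad\text{in }G. \]
\end{theorem}

\begin{proof}
Let $S$ be admissible of degree $n$. By~\eqref{Eqn:Euler} and Lemmas~\ref{Lem:Unpaired} and~\ref{Lem:Disks},
\[ \chi^-(S)\geq-\chi(S)\geq n\bigl(E-d(1-\theta)\bigr)+\Bigl(\frac12-\frac{19C}{N}\Bigr)\chi^-(S'). \]
The last term is nonnegative, so the theorem follows from~\eqref{Eqn:Scl}.
\end{proof}

\section{Surface bundles}\label{Sec:Bundles}

We now place $g$ in the fundamental group of a 3-manifold $M$, and show that the bound of Theorem~\ref{Thm:Lower} is sharp there. We treat two cases together.

\subsection{The manifolds}

\emph{The closed case.} Let $d=c$. Take $d$ squares indexed by $\ZZ/d$, with square $i+1$ glued to the right of square $i$ and square $-i$ glued above it. The commutator of these two permutations is a translation by $\pm2$, which is a $d$-cycle because $d$ is odd. So the resulting surface $\Sigma$ has one vertex, and has genus $(d+1)/2$. It is an orbifold cover of $T$. Thus $\pi_1(\Sigma)$ is a subgroup of $\Gamma$ that is transitive on the vertices of $P$.

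The torus has finitely many covers of degree $d$ branched only over the origin. So a positive power $A^\nu$ lifts to a homeomorphism $f$ of $\Sigma$, which is pseudo-Anosov. Its mapping torus $M$ is a closed orientable hyperbolic 3-manifold, by Thurston's theorem that mapping tori of pseudo-Anosov maps are hyperbolic~\cite{Thurston, Otal}. The group $\pi_1(M)$ consists of the lifts to $P$ of the powers of $f$, so it is a subgroup of $G$.

The horizontal and vertical edges of $\Sigma$, directed right and up, are loops at its vertex. We take them as the letters $a_1,\dots,a_d$ and $b_1,\dots,b_d$. Choosing $t_i\in\pi_1(\Sigma)$, we obtain $g\in\pi_1(M)$.

\emph{The cusped case.} Let $d=1$, $c=3$ and $\nu=1$. Let $\Sigma$ be the torus with the origin removed, let $f=A$, and let $M$ be the mapping torus. It is again hyperbolic. The group $\pi_1(M)$ consists of the lifts of the powers of $A$ to the universal cover of $\Sigma$. These lifts preserve the normal closure of $[a,b]^3$ in the free group $\pi_1(\Sigma)=\langle a,b\rangle$, and so they induce homeomorphisms of $P$. This gives a homomorphism $\pi_1(M)\to G$ taking $\pi_1(\Sigma)$ onto $\Gamma$.

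We take $a_1=a$ and $b_1=b$, and lift the $t_i$ to $\pi_1(\Sigma)$ in any way. Then~\eqref{Eqn:Word} defines $g\in\pi_1(M)$, which maps to the element of Definition~\ref{Def:Word}.

\subsection{Surfaces made of flat pieces}

\begin{lemma}\label{Lem:Upper}
In both cases, $\scl(g)\leq\bigl(E-d(1-\theta)\bigr)/2$ in $\pi_1(M)$.
\end{lemma}

\begin{proof}
Let $j$ be a positive multiple of $\nu$, and write $A^j(1,0)=(m,k)$. Then $m>k>0$, and $m/k\to\lambda$ as $j\to\infty$. Exchanging the coordinates conjugates $A$ to $A^{-1}$, so $A^{-j}(0,1)=(k,m)$.

Let $\alpha$ and $\beta$ be the preimages in $\Sigma$ of a horizontal and a vertical circle in the torus, missing the origin and directed right and up. The multicurve $f^j(\alpha)$ has direction $(m,k)$. It leaves each square $m$ times through the right side and $k$ times through the top. Record the bottom edge of the square for each exit to the right, and the left edge for each exit through the top. This expresses the components of $f^j(\alpha)$, up to free homotopy, as cyclic words in the letters. In the cusped case, we simply record $a$ and $b$.

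These words use each $a_i$ exactly $m$ times and each $b_i$ exactly $k$ times. Since $m>k$, no two $b$-letters are adjacent. So there are exactly $d(m-k)$ adjacent pairs of $a$-letters. The same statements hold for $f^{-j}(\beta)$, with the roles of $a$ and $b$ exchanged.

In each of these cyclic words, insert a blank between any two adjacent letters of the same kind. The result has even length, with $a$-letters only in even positions and $b$-letters only in odd positions. Its $N$th power can therefore be read along a closed path in the ring. Take $N$ such paths, starting the reading once at each even vertex, and choosing among parallel blank edges later.

Set $n=N(m+k)$. Together, these paths use each lettered edge exactly $n$ times, and they use $dN(m-k)$ blank edges between each vertex and the next. Add $2dNk$ blank paths that each go once around the ring. Now $dn$ blank edges are used between each vertex and the next, so we can arrange that each is used exactly $n$ times. Finally, add one path going $n$ times around the loop of $\calG$. We have partitioned $n$ copies of every edge of $\calG$ into closed paths.

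Take an annulus mapped to the loop $g^n$, and identify these copies with the edges appearing in $g^n$. Whenever $e'$ follows $e$ in one of the closed paths, attach a strip to the inner boundary of the annulus, joining the $t$-segment after $e$ to the $t$-segment before $e'$. There are $nE$ strips. The new inner boundary components read our closed paths and sequences of spacers. Cap off the $2dNk$ blank paths with disks. We obtain a connected oriented surface $Y$ mapped to $M$, with
\[ \chi^-(Y)=nE-2dNk. \]

Let $\phi$ be any homogeneous quasimorphism on $\pi_1(M)$. For a multicurve, write $\phi$ for the sum over its components. The values of $\phi$ on the spacer circles cancel its value on the path around the loop. The remaining inner boundary components contribute
\[ N^2\bigl(\phi(f^j(\alpha))+\phi(f^{-j}(\beta))\bigr)=N^2\bigl(\phi(\alpha)+\phi(\beta)\bigr), \]
since a curve in $\Sigma$ is freely homotopic in $M$ to its image under $f$. By Lemma~\ref{Lem:Boundary},
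\[ \bigl|\,n\phi(g)-N^2\bigl(\phi(\alpha)+\phi(\beta)\bigr)\bigr|\leq D(\phi)\,(nE-2dNk). \]
Divide by $n$ and let $j\to\infty$. Since $2k/(m+k)\to2/(\lambda+1)=1-\theta$, we obtain
\[ |\phi(g)|\leq D(\phi)\bigl(E-d(1-\theta)\bigr). \]
In particular, every homomorphism to $\RR$ vanishes on $g$, so a positive power of $g$ lies in the commutator subgroup. The lemma now follows from Theorem~\ref{Thm:Bavard}.
\end{proof}

\subsection{Irrational values}

\begin{theorem}\label{Thm:Closed}
Let $\tau\geq3$ be an integer, and let $d\geq 3$ be odd. There is a closed orientable hyperbolic 3-manifold $M$, fibering over the circle with fiber of genus $(d+1)/2$, such that for every sufficiently large integer $N$, some $g\in\pi_1(M)$ has
\[ \scl(g)=2dN-\frac{d-1}{2}+\frac d2\sqrt{\frac{\tau-2}{\tau+2}}. \]
\end{theorem}

\begin{proof}
Take $M$ and $g$ as in the closed case, with $N\geq38C$. The inclusion $\pi_1(M)\to G$ does not increase stable commutator length. So Theorem~\ref{Thm:Lower} and Lemma~\ref{Lem:Upper} give $\scl(g)=(E-d(1-\theta))/2$. Now substitute $E=4dN+1$ and the value of $\theta$.
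\end{proof}

\begin{theorem}\label{Thm:Cusped}
Let $\tau\geq 3$ be an integer, and let $M$ be the once-punctured torus bundle with monodromy $\left(\begin{smallmatrix}\tau&-1\\1&0\end{smallmatrix}\right)$. For every sufficiently large integer $N$, some $g\in\pi_1(M)$ has
\[ \scl(g)=2N+\frac12\sqrt{\frac{\tau-2}{\tau+2}}. \]
In particular, the value $2N+\sqrt5/10$ occurs in the figure-eight knot group.
\end{theorem}

\begin{proof}
Repeat the previous proof with $d=1$, using the homomorphism $\pi_1(M)\to G$ of the cusped case. When $\tau=3$, the monodromy is conjugate to $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and $M$ is the figure-eight knot complement.
\end{proof}

\begin{corollary}\label{Cor:Fields}
Every real quadratic field is generated by the stable commutator length of an element in the fundamental group of a closed hyperbolic 3-manifold. Such an element has no extremal surface.
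\end{corollary}

\begin{proof}
A real quadratic field has a unit $\lambda>1$ of norm one, and its trace $\tau$ is an integer that is at least $3$. The value in Theorem~\ref{Thm:Closed} then generates $\QQ(\theta)=\QQ(\lambda)$, which is the given field. Every ratio $\chi^-(S)/2n$ is rational, so the infimum in~\eqref{Eqn:Scl} is not attained.
\end{proof}

In Lemma~\ref{Lem:Upper}, the long curves following the two invariant directions together use all the letters equally often. This balance is special to quadratic stretch factors, and it is why a single finite word can see both directions.

\begin{question}\label{Qn:Further}
Does every closed hyperbolic 3-manifold group contain an element of irrational stable commutator length? Can transcendental values occur in hyperbolic groups? Can irrational values occur in closed surface groups?
\end{question}

\end{document}
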